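\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator*{\Res}{Res}

\title{\bf Shortest loops on random surfaces and intersection numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The limit law of the length of the shortest non-contractible loop through a random vertex of a large random quadrangulation was found by Guitter for the torus. We find it in every genus, jointly with the topological type of the loop. The answer is encoded in one polynomial per genus, whose coefficients are intersection numbers on the moduli spaces of curves. The Virasoro constraints turn out to be the decomposition of this law according to the type of the loop. From the KdV equations we obtain the centering and the fluctuations of the limit law when the genus is large.
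\end{abstract}

\section*{Introduction}

Random quadrangulations are a basic discrete model of two-dimensional gravity. Their enumeration is understood in all genera in terms of matrix models, integrable hierarchies and topological recursion \cite{BC,BGR,Eyn}. Much less is known explicitly about their metric properties. In every genus they converge, after a rescaling of the distances, to a Brownian surface \cite{BM}, but explicit laws of distances have been obtained for the sphere \cite{AW,BDG,BG} and for the torus \cite{Gui}.

The simplest metric quantity that depends on the topology is the following one. Fix $g\geq1$. Take a uniform rooted bipartite quadrangulation of genus $g$ with $n$ faces and a uniform vertex $o$ in it, and let $L_n$ be the length of the shortest non-contractible loop through $o$. Then $L_n/2$ is the analogue of the injectivity radius at $o$: it is the first radius at which the ball around $o$ contains a non-contractible cycle. Guitter \cite{Gui} raised the question of distance statistics in arbitrary genus and computed the limit law of $L_n/n^{1/4}$ for $g=1$. Bettinelli \cite{Bet} described the corresponding geodesic loops on Brownian surfaces. For $g$ proportional to $n$, Louf \cite{Louf} proved a logarithmic lower bound for this radius at the root vertex.

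To our knowledge, the law was not known explicitly for any $g\geq2$. The method of \cite{Gui} leads to a sum of multiple integrals over the cubic one-face maps of genus $g$. There is one such map on the torus, while their number grows factorially with $g$.

Here we solve the problem for all $g$. Let $\langle\tau_{d_1}\dots\tau_{d_k}\rangle_g$ be the intersection numbers of the $\psi$-classes on $\overline{\mathcal M}_{g,k}$, and put
\begin{equation}\label{Pg}
P_g(y)=1-(1-y)\sum_{d=0}^{3g-2}\frac{(2d+1)!!}{3^d}\,\frac{\lla\tau_d\rra_g}{\lla\tau_0\rra_g}\,y^d,
\qquad
\lla\tau_d\rra_g=\frac{\langle\tau_d\,\tau_2^{3g-2-d}\rangle_g}{(3g-2-d)!}.
\end{equation}
We prove that $L_n/n^{1/4}$ converges in distribution to a random variable $\Lambda_g$ with
\begin{equation}\label{main}
\Prob(\Lambda_g\leq\ell)=\frac{\Gamma(\nu)}{2\pi i}\int_{\mathcal H}e^{s}s^{-\nu}\,
P_g\!\left(\tanh^2\!\big(\sqrt{3/8}\;\ell\,s^{1/4}\big)\right)ds,
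\qquad \nu=\frac{5g-3}{2}.
\end{equation}
The contour $\mathcal H$ runs upwards along the rays $\arg s=\mp3\pi/4$, $|s|\geq1$, joined by the unit arc through $s=1$. We also obtain the joint law of the length and the topological type of the loop. For instance, in genus two the shortest loop is separating with limiting probability $1/63$. Finally, we prove that for every real $v$
\begin{equation}\label{large}
\lim_{g\to\infty}\Prob\left((90g)^{1/4}\Lambda_g>\log(240g)+v\right)=\int_0^\infty\exp\left(-s-e^{v}s^2\right)ds.
\end{equation}
The limit $n\to\infty$ is always taken first, and we make no claim about $g$ proportional to $n$.

The main step is an exact identity, valid for all $n$ and $g$, which expresses the law of $L_n$ through the law of the \emph{degree} of $o$. The degree is governed by topological recursion, and the identity turns the coordinate on the spectral curve into the hyperbolic cotangent of the distance. A relation of this kind between the boundary weight and the distance is known in the planar case, from the transfer matrix of Kawai, Kawamoto, Mogami and Watabiki \cite{KKMW} and from Krikun's skeleton decomposition \cite{Kri}.

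Section \ref{S1} recalls the facts about intersection numbers that we need and decomposes the polynomial $P_g$ with the help of the Virasoro constraints. Section \ref{S2} recalls the coding of quadrangulations by labelled maps and locates the shortest loops in it. Section \ref{S3} puts the topological recursion for maps in a form suited to the critical point. The exact generating functions are derived in Section \ref{S4}, and their scaling limit in Section \ref{S5}. Section \ref{S6} contains the proof of (\ref{large}).

\section{Intersection numbers and Virasoro constraints}\label{S1}

Let $F=\sum_g\langle\exp\sum_dT_d\tau_d\rangle_g$ be the generating function of the intersection numbers. We use its derivatives at the point $T_d=\delta_{d,2}$,
\[
\lla\tau_{d_1}\dots\tau_{d_k}\rra_g=\sum_{m\geq0}\frac1{m!}\langle\tau_{d_1}\dots\tau_{d_k}\tau_2^m\rangle_g .
\]
Only the term $m=3g-3+k-\sum d_i$ contributes, and all these numbers are nonnegative. In genus zero they vanish for $k\leq2$, and $\lla\tau_0^2\tau_d\rra_0=\delta_{d,0}$. For $g\geq1$ the string and dilaton equations give
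\begin{equation}\label{string}
\lla\tau_0^{j+1}\tau_d\rra_g=(5g-3+2j-d)\lla\tau_0^j\tau_d\rra_g+\lla\tau_0^j\tau_{d-1}\rra_g,
\end{equation}
where $\tau_{-1}=0$. By the Witten--Kontsevich theorem \cite{Wit,Kon}, for $d\geq1$ we have the KdV equations
\begin{multline}\label{kdv}
(2d+1)\lla\tau_0^2\tau_d\rra_g=\frac14\lla\tau_0^4\tau_{d-1}\rra_{g-1}\\
+\sum_{h=0}^g\Big(\lla\tau_0\tau_{d-1}\rra_h\lla\tau_0^3\rra_{g-h}+2\lla\tau_0^2\tau_{d-1}\rra_h\lla\tau_0^2\rra_{g-h}\Big).
\end{multline}
For $g\geq1$ we write $c_g=\lla\tau_0\rra_g$ and $U_g=\lla\tau_0^2\rra_g=(5g-3)c_g$. These numbers are positive and satisfy the Painlev\'e I recursion \cite{IZ}
\begin{equation}\label{PI}
U_1=\frac1{12},\qquad U_g=\frac{25(g-1)^2-1}{12}\,U_{g-1}+\frac12\sum_{h=1}^{g-1}U_hU_{g-h}\quad(g\geq2).
\end{equation}

The Virasoro constraints are conveniently written with the current of a twisted boson \cite{FKN,DVV},
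\[
J(z)=\sum_{d\geq0}\left(\frac{T_d-\delta_{d,1}}{(2d-1)!!}\,z^{2d}+\frac{(2d+1)!!}{z^{2d+2}}\frac{\partial}{\partial T_d}\right).
\]
They say that $\left({:}J(z)^2{:}+\frac1{4z^2}\right)e^F$ contains only positive powers of $z$. Put $w_{0,2}=(z_1-z_2)^{-2}$ and
\[
w_{g,k}(z_1,\dots,z_k)=\sum_{d_1,\dots,d_k}\lla\tau_{d_1}\dots\tau_{d_k}\rra_g\prod_{i=1}^k\frac{(2d_i+1)!!}{z_i^{2d_i+2}},\qquad 2g-2+k>0.
\]
For any family $f=(f_{g,k})$ and $I=\{z_1,\dots,z_k\}$ denote
\[
Q_{g,k}[f](z,I)=f_{g-1,k+2}(z,-z,I)+\sum_{h=0}^g\ \sum_{I_1\sqcup I_2=I}f_{h,|I_1|+1}(z,I_1)\,f_{g-h,|I_2|+1}(-z,I_2),
\]
with the convention $f_{0,1}=0$. At $T_d=\delta_{d,2}$ the multiplication part of the current is $-z^2(1-z^2/3)$. The constraints and their derivatives at this point therefore take the well-known form \cite{EO}
\begin{equation}\label{TRw}
w_{g,k+1}(z_0,I)=\Res_{z=0}\frac{Q_{g,k}[w](z,I)}{2z^2(1-z^2/3)}\,\frac{dz}{z_0-z}.
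\end{equation}

Let us apply this to the polynomial (\ref{Pg}). Put $y=3/z^2$ and
\[
A_g(y)=\sum_{d}a_{g,d}\,y^d,\qquad a_{g,d}=\frac{(2d+1)!!}{3^d}\,\frac{\lla\tau_d\rra_g}{c_g}.
\]
Then $w_{g,1}(z)=c_gz^{-2}A_g(y)$, so that
\begin{equation}\label{tailpol}
(z^2-3)\,w_{g,1}(z)=c_g\big(1-P_g(y)\big).
\end{equation}
We also introduce the polynomials
\begin{equation}\label{Pgh}
P_{g,0}(y)=\frac{y}{2c_g}\,w_{g-1,2}(z,-z),\qquad
P_{g,h}(y)=\frac{y}{2c_g}\,w_{h,1}(z)\,w_{g-h,1}(z)\quad(1\leq h\leq g-1).
\end{equation}
By (\ref{TRw}), the Laurent polynomial $2z^2(1-z^2/3)w_{g,1}-Q_{g,0}[w]$ is $O(z^2)$ at $z=0$. Its highest term is $-\frac23c_gz^2$, so it is equal to this term. Multiplying by $y/(2c_g)$ and using (\ref{tailpol}), we get
\begin{equation}\label{vir}
P_g(y)=\sum_{h=0}^{g-1}P_{g,h}(y).
\end{equation}
In particular, $P_g$ has nonnegative coefficients and is divisible by $y^2$. Since $P_g(1)=1$, there is an integer random variable $D_g\geq2$ with
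\begin{equation}\label{Dg}
P_g(y)=\E\,y^{D_g},\qquad a_{g,d}=\Prob(D_g>d).
\end{equation}
The first examples are
\[
P_1=y^2,\qquad P_2=\frac{7y^3+14y^4+15y^5}{36},\qquad P_{2,1}=\frac{y^3(1+y)^2}{252}.
\]

\section{Quadrangulations and labelled maps}\label{S2}

All maps are drawn on closed oriented surfaces, and all quadrangulations are bipartite. In generating functions an object is counted with the inverse of the order of its automorphism group. A quadrangulation of genus $g$ with $n$ faces has $n+2-2g$ vertices and $4n$ oriented edges. Hence the law of the pointed quadrangulation from the Introduction is proportional to this weight.

The number of rooted quadrangulations of genus $g$ with $n$ faces is asymptotic to $t_g\,n^{\nu-1}12^n$ \cite{BC}. The constant is $t_g=U_g/(2^{3g-2}\Gamma(\nu+1))$, with $U_g$ given by (\ref{PI}) \cite{BGR,GLM}. Since $U_g=2\nu c_g$, the total weight of the pointed quadrangulations is
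\begin{equation}\label{total}
(1+o(1))\,2^{1-3g}c_g\,\frac{n^{\nu-1}12^n}{\Gamma(\nu)}.
\end{equation}

A \emph{labelled map} has integer labels on its vertices, which differ by at most one along each edge. We use the following bijection, due to Chapuy, Marcus and Schaeffer \cite{CMS} for $k=1$ and to Miermont \cite{Mie} for $k\geq2$. Quadrangulations of genus $g$ with $n$ faces and $k$ distinct marked vertices $o_1,\dots,o_k$ of the same colour correspond to labelled maps $\m$ of genus $g$ with $n$ edges and $k$ numbered faces, such that the minimal label in each face is $1$. To recover the quadrangulation, one puts a vertex $o_i$ with label $0$ in the $i$th face and joins it to all corners of this face labelled $1$. Each corner with label $l>1$ is joined to the next corner of the same face with label $l-1$. The labels are then the distances to the nearest marked vertex. The bijection respects automorphisms.

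Let $k=1$ and $g\geq1$. The \emph{core} $K$ of $\m$ is what remains after leaves have been removed repeatedly. Its complement in the surface is an open disc containing $o=o_1$. The vertices of degree at least three in $K$ cut it into paths, which we call \emph{branches}.

Each branch has a dual simple loop through $o$, which crosses $K$ exactly once, on this branch. The dual loop is not contractible. Indeed, if the branch lies on a cycle of $K$, the loop crosses this cycle once and is non-separating. Otherwise the loop separates the surface into two parts, which retract onto the two components of $K$ without the branch. Both components contain cycles, so both parts have positive genus.

Let $\rho$ be the minimal label on $K$. The edges of the quadrangulation meet $K$ only at vertices. A non-contractible loop through $o$ must meet $K$, so its length is at least $2\rho$. Conversely, take a vertex of $K$ with label $\rho$ and an edge of $K$ at this vertex. From each of the two corners adjacent to this edge starts a path of length $\rho$ to $o$. The labels decrease along these paths, so they do not meet $K$ again. Together the two paths form a loop homotopic to the dual loop of a branch. Thus, as in the case of the torus \cite{Gui},
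\begin{equation}\label{Lrho}
L_n=2\rho .
\end{equation}

We call $\m$ \emph{generic} if the minimal label on $K$ occurs only at inner vertices of one branch. In this case a shortest non-contractible loop meets $K$ only at its midpoint, and it has to cross the branch there. So all shortest loops are homotopic, up to orientation, to the dual loop of this branch. We orient the branch by a fair coin. The \emph{type} of the loop is $0$ if it is non-separating. Otherwise it is the genus $h\in\{1,\dots,g-1\}$ of the side on which the branch starts.

We also need two known planar generating functions. Give the weight $t$ to each edge, and parametrize
\begin{equation}\label{param}
q=e^{-\alpha},\qquad\sigma=q+q^{-1},\qquad\theta=\frac1{\sigma^2+2},\qquad t=\theta(1-3\theta),
\end{equation}
where small $t$ corresponds to small $q$. Planted labelled trees with positive labels and root label $r$ are counted by \cite{BDG}
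\begin{equation}\label{Rr}
R_r=\frac\theta t\,\frac{(1-q^{2r})(1-q^{2r+6})}{(1-q^{2r+2})(1-q^{2r+4})},\qquad r\geq0.
\end{equation}
For $r\geq1$ let $X_r$ be the sum of $\prod_{i=1}^jtR_{l_i}^2$ over all $j\geq0$ and all sequences $r=l_0,l_1,\dots,l_j=r$ with $l_i\geq r$ and $|l_i-l_{i-1}|\leq1$. Then \cite{BG,Gui}
\begin{equation}\label{Xr}
X_r=\frac{(1-q^6)(1-q^{2r+2})^2(1-q^{4r+6})}{(1-q^2)(1-q^{2r+6})^2(1-q^{4r+2})}.
\end{equation}

\section{General maps and topological recursion}\label{S3}

Consider maps of genus $g$ with $k$ distinct numbered vertices, each with a marked corner. Let
\[
W_{g,k}(x_1,\dots,x_k)=\sum t^{\#\text{edges}}\prod_{i=1}^kx_i^{-p_i-1},
\]
where $p_i$ are the degrees of the numbered vertices. These series converge for small $t$ and $|x_i|>1/2$. By Tutte's correspondence \cite{Tut}, such a map is formed by the diagonals of a quadrangulation that join the vertices of one colour. Combining this with Section \ref{S2}, we get a second description for $(g,k)\neq(0,1)$. Namely, $W_{g,k}$ counts labelled maps with $k$ faces, positive labels and a marked corner labelled $1$ in each face, and $p_i$ is the number of corners labelled $1$ in the $i$th face.

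The $W_{g,k}$ are the correlators of the formal one-matrix model with $V'(x)=x/t-1/(1-x)$. Its planar solution is
\[
V'(x)-2W_{0,1}(x)=\frac{(1-\theta-x)\sqrt{(x-a)(x-b)}}{t\,(1-x)},\qquad a=\theta(1-2\sigma),\quad b=\theta(1+2\sigma).
\]
Put
\[
\eta=\tanh\frac\alpha2,\qquad\beta=\frac{\eta^2}3,\qquad\beta'=\frac13\tanh^2\frac{3\alpha}2,\qquad
\hbar=\frac{3^{3/2}(1+3\eta^2)^3(3+\eta^2)}{512\,(1+\eta^2)^3\,\eta^5}.
\]
We choose the coordinate $z$ on the spectral curve by
\begin{equation}\label{xz}
\frac{x-b}{x-a}=\beta z^2,\qquad\text{that is,}\qquad x=b+\frac{4\theta\sigma\beta z^2}{1-\beta z^2},
\end{equation}
with $z=\sqrt3/\eta$ at the point $x=\infty$ where the series are expanded. The ramification points are $z=0$ and $z=\infty$. The values $x=1-\theta$ and $x=1$ correspond to $z^2=3$ and $z^2=1/\beta'$. A direct substitution gives
\[
\big(V'(x)-2W_{0,1}(x)\big)\,dx=\frac1\hbar\,\frac{2z^2(1-z^2/3)}{(1-\beta z^2)^3(1-\beta'z^2)}\,dz .
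\]

The correlators of a formal one-matrix model satisfy topological recursion, see \cite[Chapter 3]{Eyn} and \cite{EO,BEO}. In our coordinate the statement is the following. One has
\begin{equation}\label{WOmega}
W_{0,2}\,dx_1dx_2=\frac{dz_1dz_2}{(z_1+z_2)^2},\qquad
W_{g,k}\prod_idx_i=\hbar^{2g-2+k}\,\Omega_{g,k}\prod_idz_i\quad(2g-2+k>0),
\end{equation}
where the symmetric functions $\Omega_{g,k}$ are determined by $\Omega_{0,2}=(z_1-z_2)^{-2}$ and
\begin{equation}\label{TRO}
\Omega_{g,k+1}(z_0,I)=\Big(\Res_{z=0}+\Res_{z=\infty}\Big)\frac{(1-\beta z^2)^3(1-\beta'z^2)}{2z^2(1-z^2/3)}\,Q_{g,k}[\Omega](z,I)\,\frac{dz}{z_0-z}.
\end{equation}

In this form the recursion depends on $t$ only through $\beta$ and $\beta'$, and it does so polynomially. Since $Q_{g,k}$ is even in $z$, induction shows that for $2g-2+k>0$ the function $\Omega_{g,k}$ is a Laurent polynomial in $z_1^2,\dots,z_k^2$ with coefficients in $\mathbb Q[\beta,\beta']$. Now set $\beta=\beta'=0$ and assume that the lower $\Omega$'s coincide with the $w$'s. Then $Q_{g,k}$ is bounded at $z=\infty$ and the rest of the integrand is $O(z^{-5})$. The residue at infinity vanishes, and (\ref{TRO}) becomes (\ref{TRw}). Hence
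\begin{equation}\label{degen}
\Omega_{g,k}\big|_{\beta=\beta'=0}=w_{g,k}.
\end{equation}

\section{Generating functions for the shortest loop}\label{S4}

Fix $g\geq1$. For $r\geq0$ let $H_r(t)$ be the generating function of pointed quadrangulations of genus $g$ in which every non-contractible loop through $o$ is longer than $2r$, with the weight $t$ per face. By (\ref{Lrho}), it counts labelled one-face maps with minimal label $1$ and $\rho>r$.

Let $\mathcal B_r$ be the set of labelled one-face maps of genus $g$ in which all labels are positive, all labels on the core exceed $r$, and some label is at most $r+1$. Let $B_r$ be its generating function, so that $B_{-1}=0$. The elements of $\mathcal B_r$ with minimal label $1$ are those counted by $H_r$. Subtracting one from all labels identifies the other elements with $\mathcal B_{r-1}$. Therefore
\[
H_r=B_r-B_{r-1}.
\]

To compute $B_r$ we prune a map $\m\in\mathcal B_r$, keeping only the vertices that are connected to the core through labels greater than $r$. The result is a one-face map of the same genus, with minimal label exactly $r+1$. Outside its core $\m$ is a forest. So each removed part is a planted tree with positive labels and root label $r$, attached by one edge to a corner labelled $r+1$. Conversely, take any labelled one-face map with minimal label $r+1$, and attach an arbitrary sequence of such trees to each of its corners labelled $r+1$. This gives an element of $\mathcal B_r$ and inverts the pruning.

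A sequence of trees has the weight $1/x_r$, where
\[
x_r=1-tR_r .
\]
Hence $B_r$ is the sum of $t^{\#\text{edges}}x_r^{-p}$ over labelled one-face maps with minimal label $1$, where $p$ is the number of corners labelled $1$. Marking one of these corners multiplies the weight by $p$, so $B_r=\int_{x_r}^\infty W_{g,1}(x)\,dx$. With $x_{-1}=\infty$ we arrive at
\begin{equation}\label{Hx}
H_r=\int_{x_r}^{x_{r-1}}W_{g,1}(x)\,dx .
\end{equation}

The points $x_r$ have a simple position on the spectral curve. With $u=q^{2r+3}$, formula (\ref{Rr}) reads
\[
\frac{tR_r}\theta=1-\frac{\sigma(\sigma^2-4)\,u}{1-\sigma u+u^2}.
\]
Using $1=\theta(\sigma^2+2)$ we get
\[
x_r-b=\theta\sigma(\sigma-2)\frac{(1+u)^2}{1-\sigma u+u^2},\qquad
x_r-a=\theta\sigma(\sigma+2)\frac{(1-u)^2}{1-\sigma u+u^2}.
\]
Since $(\sigma-2)/(\sigma+2)=3\beta$, the point $x_r$ has the coordinate
\[
\zeta_r=\sqrt3\,\coth\big((r+\tfrac32)\alpha\big).
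\]
This is also true for $r=-1$. Thus (\ref{Hx}) becomes
\begin{equation}\label{H}
H_r=\hbar^{2g-1}\int_{\zeta_r}^{\zeta_{r-1}}\Omega_{g,1}(z)\,dz .
\end{equation}
The integrand is an even Laurent polynomial, so its primitive is a Laurent polynomial too. Formula (\ref{H}) gives the exact law of $L_n$ for all $n$ and $g$.

Next we keep track of the type. For $r\geq1$ let $N_{r,h}(t)$ count the generic maps of type $h$ with minimal label $1$ and $\rho\leq r$, each orientation of the distinguished branch having the weight $1/2$. Adding $r-\rho$ to all labels, we identify them with the generic maps with positive labels whose core has minimal label exactly $r$.

Let $v'$ and $v''$ be the first and the last vertex labelled $r$ on the distinguished branch. Delete the edge of the branch that precedes $v'$ and the edge that follows $v''$. The other ends of these edges are labelled $r+1$. The piece that contains $v'$ and $v''$ is a path with labels at least $r$, with a planted tree on both sides of each vertex. Together with the two deleted edges it has the weight $t^2R_r^2X_r$.

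For $h\geq1$ the rest consists of two one-face maps, of genera $h$ and $g-h$. For $h=0$ it is a connected map of genus $g-1$ with two faces. In both cases each of the two faces has a marked corner labelled $r+1$, where a deleted edge was attached. All labels on the remaining part of the core exceed $r$, so we can prune as before. This leaves maps with labels at least $r+1$ and a marked corner labelled $r+1$ in each face.

Conversely, joining two marked corners in different faces by a path produces a one-face map. So any such data can be assembled into a generic map of type $h$, and the decomposition is a bijection. An unmarked corner labelled $r+1$ carries one sequence of trees. A marked one carries two, one on each side of the deleted edge. A face with $p$ corners labelled $r+1$ therefore has the weight $x_r^{-p-1}$, and
\[
N_{r,0}=\tfrac12t^2R_r^2X_r\,W_{g-1,2}(x_r,x_r),\qquad
N_{r,h}=\tfrac12t^2R_r^2X_r\,W_{h,1}(x_r)\,W_{g-h,1}(x_r).
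\]
By (\ref{xz}) we have $dx/dz=8\theta\sigma\beta z/(1-\beta z^2)^2$. With (\ref{WOmega}) this gives
\begin{equation}\label{N}
N_{r,h}=\hbar^{2g-2}\Big(\frac{tR_r}\theta\Big)^2X_r\,\frac{(1-\beta\zeta_r^2)^4}{128\,\sigma^2\beta^2\zeta_r^2}\times
\begin{cases}
\Omega_{g-1,2}(\zeta_r,-\zeta_r),&h=0,\\[2pt]
\Omega_{h,1}(\zeta_r)\,\Omega_{g-h,1}(\zeta_r),&h\geq1.
\end{cases}
\end{equation}

\section{Scaling limit and the type of the loop}\label{S5}

We extract the coefficients of (\ref{H}) and (\ref{N}) by the contour method of \cite{FO}, with estimates that are uniform in $r$.

The functions $\hbar$, $\beta^{\pm1}$, $\beta'$, $\sigma^{-1}$, $\zeta_r^{\pm1}$, $tR_r/\theta$ and $X_r$ are holomorphic in the disc $|q|<1$. On its compact subsets they are bounded uniformly in $r$. The same is then true for the right-hand sides of (\ref{H}) and (\ref{N}). These are even in $q$, because for small $q$ they are power series in $t$. Put $\varepsilon=\sqrt{1-12t}$. By (\ref{param}) we have $\varepsilon=1-6\theta$ and
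\[
q^2+q^{-2}=\frac{2+4\varepsilon}{1-\varepsilon}.
\]
The right-hand side avoids $[-2,2]$ when $\operatorname{Re}\varepsilon>0$. Hence $q^2$ is holomorphic, with $|q^2|<1$, for $t\in\mathbb C\setminus[1/12,\infty)$. So $H_r$ and $N_{r,h}$ are holomorphic in this slit plane and are bounded on its compact subsets uniformly in $r$.

Near $t=1/12$ we take $q$ close to $1$. Then $\sigma\to2$, $\beta'\to0$ and
\begin{equation}\label{crit}
\alpha\sim\sqrt{\frac{3\varepsilon}2},\qquad\beta\sim\frac\varepsilon8,\qquad
\hbar^2\sim\frac1{8\varepsilon^5},\qquad\frac{\hbar\,\alpha}{\sqrt3}\sim\frac1{4\varepsilon^2}.
\end{equation}
The substitution $z=\sqrt3\coth(\alpha v)$ turns (\ref{H}) into
\begin{equation}\label{Hv}
H_r=\hbar^{2g-1}\frac\alpha{\sqrt3}\int_{r+1/2}^{r+3/2}(z^2-3)\,\Omega_{g,1}(z)\,dv .
\end{equation}

Fix $\ell>0$ and let $r=\lfloor\ell n^{1/4}/2\rfloor$. In Cauchy's formula for the coefficient of $t^n$ we take the contour $12t=1-s/n$, $s\in\mathcal H$, up to the circle $|12t|=2$, and close it along this circle. Fix a small $\delta>0$. On the part of the contour where $|1-12t|\geq\delta$, the functions $H_r$ and $N_{r,h}$ are bounded, and $|12t|$ is at least a constant greater than $1$. The contribution of this part is exponentially small compared with $12^n$.

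On the remaining part $\varepsilon=(s/n)^{1/2}$ with $|s|\geq1$. By (\ref{crit}), $|\arg\alpha|\leq\pi/4$ and $n^{1/4}|\alpha|$ is bounded away from zero. Hence $\operatorname{Re}(\alpha v)$ is bounded away from zero for $v\geq r$. It follows that $z^{\pm1}$ in (\ref{Hv}), as well as $\zeta_r^{\pm1}$, $tR_r/\theta$ and $X_r$, are bounded uniformly in $n$ and $s$. Therefore $\varepsilon^{5g-3}H_r$ and $\varepsilon^{5g-3}N_{r,h}$ are uniformly bounded.

For fixed $s$ and $n\to\infty$ we have $tR_r/\theta\to1$, $X_r\to3$, and both $3/z^2$ and $3/\zeta_r^2$ tend to
\[
y=\tanh^2\big(\sqrt{3/8}\;\ell\,s^{1/4}\big).
\]
Using (\ref{degen}) and (\ref{crit}), and then (\ref{tailpol}) and (\ref{Pgh}), we find
\[
\varepsilon^{5g-3}H_r\to2^{1-3g}c_g\big(1-P_g(y)\big),\qquad
\varepsilon^{5g-3}N_{r,h}\to2^{1-3g}c_g\,P_{g,h}(y).
\]
Moreover, $\varepsilon^{3-5g}=(s/n)^{-\nu}$. The factor $(1-s/n)^{-n-1}$ tends to $e^s$ and decays exponentially in $|s|$ on this part of the contour, uniformly in $n$. So dominated convergence applies.

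For a polynomial $P$ denote
\[
\mathcal I_\ell[P]=\frac{\Gamma(\nu)}{2\pi i}\int_{\mathcal H}e^ss^{-\nu}P(y)\,ds .
\]
By Hankel's formula $\mathcal I_\ell[1]=1$. Dividing the coefficients of $t^n$ by (\ref{total}), we obtain
\begin{align}
\lim_{n\to\infty}\Prob\big(L_n\leq\ell n^{1/4}\big)&=\mathcal I_\ell[P_g],\label{lim1}\\
\lim_{n\to\infty}\Prob\big(L_n\leq\ell n^{1/4},\ \m\text{ is generic of type }h\big)&=\mathcal I_\ell[P_{g,h}].\label{lim2}
\end{align}
The hyperbolic tangent is bounded in the sector $|\arg|\leq\pi/4$. Hence $\mathcal I_\ell[P]$ is continuous in $\ell$, tends to $P(0)$ as $\ell\to0$, and tends to $P(1)$ as $\ell\to\infty$. Since $P_g(0)=0$ and $P_g(1)=1$, the limit (\ref{lim1}) is a distribution function. This proves (\ref{main}).

By the Virasoro identity (\ref{vir}), the limits (\ref{lim2}) add up to (\ref{lim1}). So the map is generic with probability tending to one. Thus the shortest loop is asymptotically unique up to homotopy and orientation, and (\ref{lim2}) is the joint law of its length and type. In particular,
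\begin{equation}\label{sep}
\lim_{n\to\infty}\Prob(\text{the shortest loop is separating})
=\sum_{h=1}^{g-1}P_{g,h}(1)=\frac1{18c_g}\sum_{h=1}^{g-1}c_hA_h(1)\,c_{g-h}A_{g-h}(1).
\end{equation}
For $g=2$ this equals $1/63$.

The law (\ref{main}) becomes simpler if the area is made random. Let $\gamma_\nu$ be a gamma variable with parameter $\nu$, independent of $\Lambda_g$, and put
\[
Y_g=\sqrt{3/8}\;\gamma_\nu^{1/4}\Lambda_g .
\]
For $x>0$ let $f(s)=s^{-\nu}P_g(\tanh^2(xs^{1/4}))$. We condition on $\gamma_\nu=\lambda$, rescale $s$ by $\lambda$ in (\ref{main}), and deform the contour to $\frac12\mathcal H$. This gives
\[
\Prob(Y_g\leq x)=\int_0^\infty e^{-\lambda}\int_{\frac12\mathcal H}e^{\lambda s}f(s)\,\frac{ds}{2\pi i}\,d\lambda
=\int_{\frac12\mathcal H}\frac{f(s)}{1-s}\,\frac{ds}{2\pi i}.
\]
The double integral converges absolutely. Closing the last contour to the right we get $f(1)$, that is,
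\begin{equation}\label{Y}
\Prob(Y_g\leq x)=P_g(\tanh^2x).
\end{equation}
This gives all moments of $\Lambda_g$. For example,
\[
\E\,\Lambda_g=\sqrt{\frac83}\,\frac{\Gamma(\nu)}{\Gamma(\nu+1/4)}\sum_{d=0}^{3g-2}\frac{a_{g,d}}{2d+1}.
\]

\section{KdV equations and the large genus limit}\label{S6}

By (\ref{Dg}) and (\ref{Y}), the behaviour of $\Lambda_g$ for large $g$ is determined by that of the numbers $a_{g,d}$. We begin with an estimate for the quadratic term in (\ref{PI}). Let
\[
\pi_g=\prod_{m=1}^{g-1}\frac{25m^2-1}{12},\qquad V_g=\frac{U_g}{\pi_g}.
\]
The sequence $\pi_g$ is log-convex, with $\pi_1=1$, $\pi_2=2$ and $\pi_{m+1}\geq2m^2\pi_m$. In particular, $\pi_h\pi_{g-h}\leq2\pi_{g-2}$ for $2\leq h\leq g-2$, and so
\[
\sum_{h=1}^{g-1}\pi_h\pi_{g-h}\leq\frac{2\pi_g}{(g-1)^2}.
\]
Then (\ref{PI}) gives $V_{g-1}\leq V_g\leq V_{g-1}+V_{g-1}^2/(g-1)^2$. Hence $1/V_{g-1}-1/V_g\leq(g-1)^{-2}$, and $1/12\leq V_g\leq1/10$ for all $g$. Therefore
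\begin{equation}\label{Uest}
\sum_{h=1}^{g-1}U_hU_{g-h}=O(U_g/g^2),\qquad
\frac{(5g-6)(5g-4)}{12}\,U_{g-1}=U_g\big(1+O(g^{-2})\big).
\end{equation}
Since $c_hA_h(1)\leq(3h-1)c_h\leq U_h$, this already shows that the probability (\ref{sep}) is $O(1/g)$.

For $g\geq1$ and $j\geq0$ put
\[
a^{(j)}_{g,d}=\frac{(2d+1)!!}{3^d}\,\frac{\lla\tau_0^j\tau_d\rra_g}{\lla\tau_0^{j+1}\rra_g},
\]
so that $a^{(0)}_{g,d}=a_{g,d}$ and $a^{(j)}_{g,0}=1$. For $d\geq1$ equation (\ref{string}) reads
\begin{equation}\label{stra}
a^{(j+1)}_{g,d}=\Big(1-\frac dM\Big)a^{(j)}_{g,d}+\frac{2d+1}{3M}\,a^{(j)}_{g,d-1},\qquad M=5g-3+2j .
\end{equation}
The left-hand side vanishes unless $d\leq3g-1+j\leq M$. In this range the two coefficients are nonnegative and their sum is at most one. Starting from (\ref{Dg}), we conclude that $0\leq a^{(j)}_{g,d}\leq1$ and $a^{(j)}_{g,1}=1$.

Let $g\geq2$ and $d\geq2$, and multiply (\ref{kdv}) by $(2d-1)!!/3^d$. The left-hand side becomes $(5g-1)U_g\,a^{(2)}_{g,d}$. The first term on the right becomes
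\[
\frac{(5g-6)(5g-4)(5g-2)}{12}\,U_{g-1}\,a^{(4)}_{g-1,d-1}.
\]
In the sum the term $h=0$ vanishes, the term $h=g$ is at most $U_g/3$, and each of the other terms is at most $5g\,U_hU_{g-h}$. By (\ref{Uest}) we get, uniformly in $d\geq2$,
\[
a^{(2)}_{g,d}=a^{(4)}_{g-1,d-1}+O(1/g).
\]
Now let $d=O(\sqrt g)$, so that $d^2/g^2=O(1/g)$. Applying (\ref{stra}) twice, we obtain
\begin{equation}\label{walk}
a^{(2)}_{g,d}=\Big(1-\frac{2d}{5g}\Big)a^{(2)}_{g-1,d-1}+\frac{4d}{15g}\,a^{(2)}_{g-1,d-2}+O(1/g).
\end{equation}

Fix $C>0$ and a large integer $G$, and consider $d\leq C\sqrt G$ and $G-C\sqrt G\leq g\leq G$. In this range we may replace $g$ by $G$ in the coefficients of (\ref{walk}), at the cost of $O(1/G)$. The sequence $f_d=\exp(-d^2/(15G))$ satisfies the same relation up to $O(1/G)$, because $\frac25-\frac4{15}=\frac2{15}$ and
\[
f_d=\Big(1-\frac{2d}{15G}\Big)f_{d-1}+O(1/G),\qquad f_{d-2}=f_{d-1}+O(G^{-1/2}).
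\]
Let $\delta_d$ be the maximum of $|a^{(2)}_{g,d'}-f_{d'}|$ over $0\leq d'\leq d$ and $G-C\sqrt G+d\leq g\leq G$. Then $\delta_1=O(1/G)$. The coefficients in (\ref{walk}) are nonnegative and their sum is at most one, so $\delta_d\leq\delta_{d-1}+O(1/G)$. Hence $\delta_d=O(G^{-1/2})$. Also $a_{G,d}=a^{(2)}_{G,d}+O(G^{-1/2})$ by (\ref{stra}). We have proved that for every $C$
\[
a_{g,d}=\exp\Big(-\frac{d^2}{15g}\Big)+O(g^{-1/2}),\qquad 0\leq d\leq C\sqrt g .
\]
By (\ref{Dg}), this means that $D_g/\sqrt{15g}$ converges in distribution to $\sqrt{E_1}$, where $E_1$ is a standard exponential variable.

Finally, take $x=\frac14(\log(240g)+v)$ in (\ref{Y}). Then $\log\tanh^2x\sim-4e^{-2x}=-e^{-v/2}/\sqrt{15g}$, and
\[
\Prob\big(4Y_g\leq\log(240g)+v\big)=\E\,(\tanh^2x)^{D_g}\longrightarrow
\E\exp\big(-e^{-v/2}\sqrt{E_1}\big)=\Prob\big(E_1\leq e^vE_2^2\big),
\]
where $E_2$ is an independent copy of $E_1$. By the definition of $Y_g$,
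\[
4Y_g=(90g)^{1/4}\Lambda_g\,\Big(\frac{2\gamma_\nu}{5g}\Big)^{1/4}.
\]
The last factor is $1+O(g^{-1/2})$ in probability, while $Y_g=O(\log g)$ in probability. So this factor can be dropped, and
\[
(90g)^{1/4}\Lambda_g-\log(240g)\longrightarrow\log\frac{E_1}{E_2^2}
\]
in distribution. Since $\Prob(E_1>e^vE_2^2)=\int_0^\infty\exp(-s-e^vs^2)\,ds$, this is (\ref{large}).

\begin{thebibliography}{99}

\bibitem{BC} E.~A.~Bender and E.~R.~Canfield, \emph{The asymptotic number of rooted maps on a surface}, J. Combin. Theory A {\bf 43} (1986) 244.

\bibitem{BGR} E.~A.~Bender, Z.~Gao and L.~B.~Richmond, \emph{The map asymptotics constant $t_g$}, Electron. J. Combin. {\bf 15} (2008) R51.

\bibitem{Eyn} B.~Eynard, \emph{Counting Surfaces}, Progress in Mathematical Physics {\bf 70}, Birkh\"auser, 2016.

\bibitem{BM} J.~Bettinelli and G.~Miermont, \emph{Compact Brownian surfaces II. Orientable surfaces}, arXiv:2212.12511.

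\bibitem{AW} J.~Ambj{\o}rn and Y.~Watabiki, \emph{Scaling in quantum gravity}, Nucl. Phys. B {\bf 445} (1995) 129.

\bibitem{BDG} J.~Bouttier, P.~Di~Francesco and E.~Guitter, \emph{Geodesic distance in planar graphs}, Nucl. Phys. B {\bf 663} (2003) 535.

\bibitem{BG} J.~Bouttier and E.~Guitter, \emph{The three-point function of planar quadrangulations}, J. Stat. Mech. (2008) P07020.

\bibitem{Gui} E.~Guitter, \emph{Distance statistics in large toroidal maps}, J. Stat. Mech. (2010) P04018, arXiv:1003.0372.

\bibitem{Bet} J.~Bettinelli, \emph{Geodesics in Brownian surfaces (Brownian maps)}, Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 52} (2016) 612, arXiv:1401.3602.

\bibitem{Louf} B.~Louf, \emph{Planarity and non-separating cycles in uniform high genus quadrangulations}, arXiv:2012.06512.

\bibitem{KKMW} H.~Kawai, N.~Kawamoto, T.~Mogami and Y.~Watabiki, \emph{Transfer matrix formalism for two-dimensional quantum gravity and fractal structures of space-time}, Phys. Lett. B {\bf 306} (1993) 19.

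\bibitem{Kri} M.~Krikun, \emph{Local structure of random quadrangulations}, arXiv:math/0512304.

\bibitem{Wit} E.~Witten, \emph{Two-dimensional gravity and intersection theory on moduli space}, Surveys Diff. Geom. {\bf 1} (1991) 243.

\bibitem{Kon} M.~Kontsevich, \emph{Intersection theory on the moduli space of curves and the matrix Airy function}, Commun. Math. Phys. {\bf 147} (1992) 1.

\bibitem{IZ} C.~Itzykson and J.-B.~Zuber, \emph{Combinatorics of the modular group II: the Kontsevich integrals}, Int. J. Mod. Phys. A {\bf 7} (1992) 5661.

\bibitem{FKN} M.~Fukuma, H.~Kawai and R.~Nakayama, \emph{Continuum Schwinger--Dyson equations and universal structures in two-dimensional quantum gravity}, Int. J. Mod. Phys. A {\bf 6} (1991) 1385.

\bibitem{DVV} R.~Dijkgraaf, H.~Verlinde and E.~Verlinde, \emph{Loop equations and Virasoro constraints in non-perturbative two-dimensional quantum gravity}, Nucl. Phys. B {\bf 348} (1991) 435.

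\bibitem{EO} B.~Eynard and N.~Orantin, \emph{Invariants of algebraic curves and topological expansion}, Commun. Number Theory Phys. {\bf 1} (2007) 347.

\bibitem{GLM} S.~Garoufalidis, T.~T.~Q.~L\^e and M.~Mari\~no, \emph{Analyticity of the free energy of a closed 3-manifold}, SIGMA {\bf 4} (2008) 080.

\bibitem{CMS} G.~Chapuy, M.~Marcus and G.~Schaeffer, \emph{A bijection for rooted maps on orientable surfaces}, SIAM J. Discrete Math. {\bf 23} (2009) 1587.

\bibitem{Mie} G.~Miermont, \emph{Tessellations of random maps of arbitrary genus}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009) 725.

\bibitem{Tut} W.~T.~Tutte, \emph{A census of planar maps}, Canad. J. Math. {\bf 15} (1963) 249.

\bibitem{BEO} G.~Borot, B.~Eynard and N.~Orantin, \emph{Abstract loop equations, topological recursion and new applications}, Commun. Number Theory Phys. {\bf 9} (2015) 51.

\bibitem{FO} P.~Flajolet and A.~Odlyzko, \emph{Singularity analysis of generating functions}, SIAM J. Discrete Math. {\bf 3} (1990) 216.

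\end{thebibliography}

\end{document}
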